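# Separating cycles and an isoperimetric inequality for the flip graph of planar triangulations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Markov chain on triangulations of the sphere with $n$ vertices that flips a random edge at each step. We prove that its relaxation time is at most $n^{2+o(1)}$, so that its mixing time is at most $n^{3+o(1)}$. As a consequence, the flip graph satisfies an isoperimetric inequality with constant $n^{-1-o(1)}$. The proof uses flips to carry out cut-and-paste operations along short separating cycles made of geodesics.

## 1. Introduction

Uniform triangulations and quadrangulations are the basic discrete models of two-dimensional random geometry. One of their main features is the absence of bottlenecks. Le Gall and Paulin [12] showed that a large random quadrangulation cannot be cut into two macroscopic parts by a cycle much shorter than its diameter. Le Gall and Lehéricy [11] made this quantitative in the uniform infinite planar quadrangulation: up to a logarithmic factor, a simply connected region of volume $m$ containing the root has at least $m^{1/4}$ boundary edges. The cycles of Krikun [10], which are concatenations of geodesics, show that this exponent is the right one.

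We ask the same question one level higher: does the set of all triangulations have bottlenecks? Let $\mathbb T_n$ be the set of rooted triangulations of the sphere with $n\ge4$ vertices, loops and multiple edges being allowed. Given an edge $e$ of $t\in\mathbb T_n$, we obtain $t^e$ by erasing $e$ and drawing the other diagonal of the resulting quadrangle. If both sides of $e$ lie in the same triangle, then $t^e=t$. If $e$ is the root, the new edge becomes the root, with a uniformly random orientation. The *flip walk* stays put with probability $1/2$ and otherwise flips a uniform edge. It is irreducible (see [3]) and reversible for the uniform law. Flips have been used to simulate two-dimensional quantum gravity since the 1980s [9].

The speed of this chain is tied to separating cycles. Budzinski [3] proved that the mixing time is at least of order $n^{5/4}$, because a short cycle separating two large regions survives that long. For quadrangulations, Caraceni and Stauffer [5] placed the relaxation time between $n^{5/4}$ and $n^{11/2}$, and Caraceni [4] obtained the same upper bound for edge rotations of general maps. For triangulations of the sphere, we know of no earlier polynomial upper bound. Flips of a convex polygon [6, 16] form a different chain, on a Catalan family.

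For $f:\mathbb T_n\to\mathbb R$ and $t$ uniform in $\mathbb T_n$, set
$$\mathcal E(f)=\mathbb E\sum_e\big(f(t^e)-f(t)\big)^2 .$$

**Theorem 1.** *For every $\varepsilon>0$, there is a constant $C_\varepsilon$ such that the following holds for every $n\ge 4$.*

*(i) For every $f:\mathbb T_n\to\mathbb R$, we have $\operatorname{Var}(f)\le C_\varepsilon\, n^{1+\varepsilon}\,\mathcal E(f)$.*

*(ii) The flip walk has relaxation time at most $C_\varepsilon n^{2+\varepsilon}$ and mixing time at most $C_\varepsilon n^{3+\varepsilon}$.*

We do not determine the true exponents, and we make no claim for quadrangulations.

Here is the idea of the proof. We give exponential lengths to the edges of the dual map and code the result by a tree. A subtree corresponds to a region of the map that is cut out by two geodesics. We first bound the variance of $f$ by the effect of regrafting subtrees at all scales, losing only a factor $n^{o(1)}$. We then carry out each regrafting by dragging the region along a geodesic. Dragging a cycle of length $n^{1/4}$ over a distance $n^{1/4}$ takes $n^{1/2}$ flips, and the congestion is of order $n^{1/2}$. The product is the factor $n$ in (i). These orders of magnitude hold only for typical maps, so we arrange that the region being moved has always been averaged over.

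Several tools come from earlier work. The coding is a continuous version of the bijections of Schaeffer [17] and of Bouttier, Di Francesco and Guitter [2]. Cubic maps with exponential lengths were studied by Ambjørn and Budd [1]. Comparing flips with moves on trees is the strategy of [5], and regrafting dynamics were studied by Evans and Winter [7]. The variance decomposition is in the spirit of Lu and Yau [14]. The way we discard atypical configurations is borrowed from Martinelli and Toninelli [15].

Theorem 1 answers the question above.

**Corollary 2.** *For every $\varepsilon>0$, there is $c_\varepsilon>0$ such that, for every $A\subset\mathbb T_n$ with $|A|\le|\mathbb T_n|/2$,*
$$\sum_{t\in A}\sum_e\mathbb P(t^e\notin A)\ge c_\varepsilon\, n^{-1-\varepsilon}|A| .$$

Section 2 describes the coding and collects the counting results that we need. Section 3 proves the variance estimate at one scale, and Section 4 bounds the cost of a regrafting. Section 5 combines them to prove Theorem 1 and Corollary 2. The Appendix proves a lemma on typical trees, stated at the end of Section 2.

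## 2. Preliminaries

### 2.1. Planted maps and slides

A *planted map* is a planar map with one vertex of degree 1, the *origin*, and all other vertices of degree 3. Passing to the dual and attaching a pendant edge on the left of the root identifies $\mathbb T_n$ with the set of planted maps with $n$ faces. We regard $f$ as a function on this set.

To flip an edge joining two distinct vertices of degree 3 is to contract it and expand it in the other planar way. To flip the pendant edge is to reverse the cyclic order at its endpoint of degree 3. Flipping a loop has no effect.

One end of an edge can be *slid* along the boundary of a face. Each time it passes a vertex, one edge is flipped. For a vertex $x$ of a planted map $G$, let $\Theta_r(G,x)$ be the largest value of $|f(G)-f(G')|$ over the maps $G'$ obtained as follows. We choose an edge incident to $x$. We either flip it, or slide one of its ends and then the other, each past at most $r$ vertices.

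**Lemma 3.** *If $G$ is uniform, then $\mathbb E\sum_x\Theta_r(G,x)^2\le Cr^4\,\mathcal E(f)$.*

*Proof.* One step of a slide in a given direction acts injectively on pairs made of a planted map and a half-edge. An edge has $O(r^2)$ double slides, each with at most $2r$ steps. By the Cauchy–Schwarz inequality, the left side is at most $Cr^4\,\mathbb E\sum_e(f(G^e)-f(G))^2$.

The flips in this sum are flips of the triangulation, except those of the pendant edge and its two neighbours. These only move the root of the cubic map to an oriented edge sharing a vertex with it. It is enough to produce such a displacement by a bounded number of flips within bounded distance of the root, since each flip then serves a bounded number of displacements.

A root that is not a loop is reversed by flipping it twice. Two adjacent edges that are neither loops nor parallel are exchanged by five alternating flips (the pentagon relation). For two parallel edges, we pass through the third edge at a common vertex, which is not parallel to them since $n\ge4$. If the root is a loop, we flip the adjacent edge, which makes the two edges parallel, move the root to that edge, and flip it back. All these operations are reversible. ∎

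### 2.2. The coding tree

A *height tree* is a finite plane tree whose edges, called *segments*, have positive lengths. It carries a height function, defined up to an additive constant, with slope $\pm1$ on each segment. Its vertices are of three kinds:

- *leaves*, which have degree 1 and are local minima;
- *peaks*, which have degree 2 and are local maxima;
- *nodes*, which have one descending and two ascending segments.

The tree is rooted at a leaf. If it has $n$ leaves, it has $n-2$ nodes and $n-1$ peaks. Its *shape* is what remains when lengths are forgotten and slopes are kept. Its *basins* are the components of the complement of the peaks.

Going around the tree at unit speed, we obtain its *contour*, a circle carrying a height function $H$. Each peak gives two local maxima of $H$. Each leaf gives one local minimum, and so does each node, at the corner between its ascending segments. The tree is *generic* if these minima have distinct heights.

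For a generic tree, identify two points of the contour if they have the same height and $H$ is nowhere smaller on one of the two arcs joining them. The quotient is a plane binary tree $\Gamma$, planted at the global minimum, whose other leaves are the local maxima. Now join the two leaves of $\Gamma$ that come from each peak. These pairs do not cross, so we obtain a planted map $G$ with edge lengths. Its vertices correspond to the leaves and nodes of the height tree, and its faces to the basins. The distance from the origin is $H-\min H$.

From now on, $\mathcal T$ is a height tree with $n$ leaves, uniform shape, and independent exponential lengths of mean 1.

**Lemma 4.** *The map $G$ associated with $\mathcal T$ is uniform. Given $G$, its edge lengths are independent exponential variables of mean 1.*

*Proof.* Take a planted map with generic lengths, and let $H$ be the distance from the origin. Each edge outside the tree of geodesics contains one local maximum of $H$. Code the restriction of $H$ to the boundary of each face by a tree, as above, and glue these trees at the local maxima. This inverts the construction. The root leaf corresponds to a choice of one of the $n$ faces.

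Both objects are parametrized by the heights of the leaves, nodes and peaks, modulo translation. The Jacobian is $1$ for the segment lengths and $2^{n-1}$ for the edge lengths. In both objects, the total length is half the total variation of $H$. The bijection therefore preserves the measure $e^{-\text{total length}}\,d\mathrm{Leb}$, up to a constant. ∎

A *ladder* is a sequence of local minima, met in this order along the contour in one of the two directions, such that each is the lowest point of the arc leading to it from the first. Its terms are vertices on one geodesic of $G$. Let $\mathsf L(r)$ be the property that no ladder with more than $r$ terms has all its heights in an interval of length 1. Counting self-avoiding paths gives
$$\mathbb P(\mathsf L(r)\text{ fails}\mid G)\le 6n\,2^r/r!\,.\tag{1}$$

A vertex of $G$ is *$\eta$-tight* if it is incident to an edge of $\Gamma$ shorter than $\eta$. This edge of $\Gamma$ is either a whole edge of $G$, or a part of an edge $e=xy$ that no geodesic to a vertex uses. In the second case its length is $(\ell_e+H(y)-H(x))/2$, where $H(x)$ and $H(y)$ can be computed without $e$. Hence
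$$\mathbb P(x\text{ is }\eta\text{-tight}\mid G)\le9\eta .\tag{2}$$

### 2.3. Pieces

A *piece* is defined like a height tree, but it has two distinguished vertices of degree 1, its *entrance* and its *exit*. These two *ends* are not counted as leaves and need not be local minima. An end has type $u$ if the height increases when we enter the piece from it, and type $d$ otherwise. The *spine* is the path between the ends. The *size* is the number of leaves, which equals the number of nodes. We write $\mu$ for the law of a piece of given types and size, with uniform shape and independent exponential lengths.

Let $T$ have law $\mu$ and size $m\ge1$, and let $z$ be a uniform leaf. The path from $z$ meets the spine at a node $w$, which cuts $T$ into three pieces. *Arm 1* runs from the entrance to $w$, *arm 2* from $w$ to the exit, and *arm 3* from $w$ to $z$. We set
$$\xi=(s,i,m_1,m_2,m_3),$$
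where $s$ is the side of the spine on which $z$ lies, $i$ is the arm that descends from $w$, and $m_j$ is the size of arm $j$. Given $\xi$, the arms are independent and have laws $\mu$. A piece of size 0 consists of one or two segments, and in that case we set $\xi=T$.

### 2.4. Enumeration

Let $U(x)$ count shapes of height trees by their non-root leaves. Let $V(x)$ count the analogous trees whose root is a local maximum. Then $U=V+U^2$ and $V=x+2UV$, so that $x=U(1-U)(1-2U)$. By [8, Theorem VI.6], both series have a unique dominant singularity, of square-root type, at $\rho=\sqrt3/18$. Moreover $V(\rho)=1/6$.

Let $K_{\alpha\beta}(m)$ be the number of shapes of pieces with types $(\alpha,\beta)$ and size $m$. Decomposing along the spine, the matrix of generating functions is
$$\sum_{k\ge0}J(NJ)^k=U'\begin{pmatrix}1&1-2U\\1-2U&2V\end{pmatrix},\qquad J=\begin{pmatrix}1&1\\1&0\end{pmatrix},\quad N=\begin{pmatrix}2V&2U\\2U&0\end{pmatrix}.$$
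All the numbers $K_{\alpha\beta}(m)$ are positive, except $K_{dd}(0)$. The matrix multiplying $U'$ has rank one at $\rho$, so there are constants $v_u,v_d>0$ such that
$$K_{\alpha\beta}(m)\sim v_\alpha v_\beta\,\rho^{-m}m^{-1/2}.\tag{3}$$
Shapes whose spine is monotone in a given direction are counted by $1/(1-2U)$, so their number is $O(\rho^{-m}m^{-3/2})$.

By (3), every possible value of $\xi$ has probability comparable to
$$\nu(m_1,m_2)=\big((m+1)(m_1+1)(m_2+1)(m_3+1)\big)^{-1/2}.\tag{4}$$
All values with $i=3$ are possible.

Marking a point on a segment of length $\ell=\ell_1+\ell_2$ transforms $e^{-\ell}d\ell\,dc$ into $e^{-\ell_1-\ell_2}d\ell_1d\ell_2$. Thus marking a point on the spine cuts a piece into two pieces with opposite types at the cut. Marking $p$ points and using (3), we find that the $p$-th moment of the spine length is asymptotic to $c^p\,\Gamma(1+p/2)\,m^{p/2}$ for some $c>0$. The rescaled length therefore has a Rayleigh limit, and
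$$\lim_{\lambda\to0}\ \limsup_{m\to\infty}\ \mu(\text{spine length}<\lambda\sqrt m)=0.\tag{5}$$

### 2.5. Grafts and elementary moves

A *graft* is a branch $B$ that leaves a node, its *base*, along an ascending segment. Removing $B$ and merging the other two segments at the base leaves a *host* $A$, with a point $c$ on its contour. Conversely, $B$ can be attached at any point $c$ of the contour of $A$ other than a vertex. The contour of the resulting tree $A\oplus_cB$ is obtained by inserting a translate of the contour of $B$ at $c$. Summing over grafts under $\mu$ amounts to integrating over $(A,B)$ and then over $c$ with respect to Lebesgue measure.

Fix integers $q$ and $m_0$. A piece of positive size is given *marks* $\mathbf z=(z_0,\dots,z_q)$, which are independent uniform leaves, with $z_0=z$. The marks and the two ends are called *special points*.

For a graft $B$, let $S$ be the set of points of the contour of $A$ that satisfy two conditions:

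- they lie in a basin that meets the subtree spanned by the special points of $A$;
- they are joined to $c$ by an arc of the contour that passes through no end.

The graft is *admissible* if $B$ contains a special point, $A$ contains at least two, and $c\in S$. Apart from doing nothing, the *elementary moves* are the following.

1. A *regrafting* moves an admissible graft to another point of $S$.
2. An *exchange* replaces $A\oplus_{c_1}B_1\oplus_{c_2}B_2$ by $A\oplus_{c_1}B_2\oplus_{c_2}B_1$. Here $A$ contains the entrance, $B_1$ contains the exit, $B_1$ is admissible in the first tree, and $B_2$ is admissible in the second.
3. A *stretch*, allowed only if $m\le m_0$, changes the length of one segment by at most 1.

An exchange splits into two regraftings. In the first tree, move $B_1$ just past $B_2$, as seen from $c_1$. In the second, move $B_2$ to just before $B_1$. The two resulting trees differ by an arbitrarily small translation of both grafts along a segment.

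An elementary move cuts the contour into at most four arcs, which it translates and permutes, possibly inserting monotone parts. Hence, if a height tree satisfies $\mathsf L(r)$, it satisfies $\mathsf L(10r)$ after such a move or its inverse.

### 2.6. An estimate on typical pieces

Fix $\varepsilon\in(0,1)$ and set $R=\lceil n^\varepsilon\rceil$. For a path $\gamma$ in a tree, let $\Sigma(\gamma)=\sum_b\sqrt{|b|}$. The sum is over the branches that leave $\gamma$ at its interior nodes, and $|b|$ is the number of leaves and ends in $b$.

Fix a direction for the contour. A graft $B'$ inside a graft $B$ is *exposed in $B$* if the contour of $B$, followed from its base, does not go below the base of $B'$ before entering $B'$.

A piece of size $m$ is *regular* if:

- **(R1)** its heights lie in an interval of length $Rn^{1/4}$;
- **(R2)** each basin has total length at most $R$ and at most $R$ nodes;
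- **(R3)** $\Sigma(\gamma)\le R\sqrt{m+1}$ for every path $\gamma$;
- **(R4)** for neither direction is there a sequence of $R$ grafts, containing no end, each exposed in the previous one.

**Lemma 5.** *For every $p$, a piece with law $\mu$ and size $m\le n$ is regular with probability $1-O(n^{-p})$, uniformly in $m$.*

The proof is in the Appendix.

## 3. Resampling a piece

The next proposition says that elementary moves control the part of the variance explained by $\xi$, up to an arbitrarily small remainder.

**Proposition 6.** *Let $\kappa>0$. There are $q$, $m_0$ and $C$ with the following property. For all types and sizes, one can construct from $(T,\mathbf z)$ a random piece $T'$, obtained by an elementary move, such that the law of $(T',\mathbf z)$ is at most $C$ times that of $(T,\mathbf z)$ and, for every bounded $F$,*
$$\operatorname{Var}\big(\mathbb E[F(T)\mid\xi]\big)\le C\Delta^2+\kappa\operatorname{Var}(F(T)),\qquad \Delta=\big\|\,\mathbb E\big[\,|F(T)-F(T')|\ \big|\ \xi\big]\big\|_2 .$$

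*Proof.* We choose $T'$ uniformly from a bounded list of random moves, which we describe as they are needed. Assume that $F(T)$ is centred, and set $\varphi=\mathbb E[F(T)\mid\xi]$. All norms are $L^2$ norms.

We first treat large $m$, with parameters $0<\delta\ll\eta\ll1$. Partition the plane of $(m_1/m,m_2/m)$ into squares of side $\delta$, called *boxes*. Let $\mathcal U$ be the union of the boxes contained in $\{m_3\ge\eta m\}$. Its complement lies in $E=\{m_3\le2\eta m\}$.

*Step 1: arm 3 is small.* Let $g=\varphi\mathbf 1_E$. Then $\|g\|^2=\mathbb E[Fg]\le\|F\|\,\|\mathbb E[g\mid T]\|$, and
$$\|\mathbb E[g\mid T]\|^2\le\mathbb E\big[g^2\,\mathbb P(E\mid T)\big].$$
Here $\mathbb P(E\mid T)$ is the fraction of leaves lying in branches off the spine with at most $2\eta m+1$ leaves. Given $\xi\in E$, arm 3 contains $O(\eta m)$ such leaves. By (4), each other arm contains on average $O(\sqrt m\sqrt{\eta m})$ of them. Therefore
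$$\|\varphi\mathbf 1_E\|\le C\eta^{1/4}\|F\|.\tag{6}$$

*Step 2: oscillations inside a box.* Let $j\in\{1,2\}$. If $i\ne j$, arm $j$ is a graft. Its host $A$ is a piece of size $a=m-1-m_j$ whose spine ends at $z$. Our first two moves regraft arm $j$ at a uniform point on the two sides of this spine, and do nothing if $i=j$. They preserve the law of $(T,\mathbf z)$. Let $Q_j$ be the corresponding conditional expectation.

A *window* is a subset of $\mathcal U\cap\{i\ne j\}$ obtained by fixing $m_j$ and the box. Let $g$ be a function of $\xi$ that vanishes off the windows and has mean zero on each of them. We claim that, for any $\kappa'>0$,
$$\|Q_jg\|\le\kappa'\|g\|\tag{7}$$
provided that $\delta$ is small enough given $\eta$, and that $m$ is large.

To prove this, condition on $m_j$ and on $i\ne j$, so that $a\ge\eta m$. The pair $(A,c)$ has law proportional to $\mu(dA)\,dc$. Let $L$ be twice the spine length of $A$, so that $\mu(L)\asymp\sqrt a$. The value of $\xi$ is determined by the side of $c$, by $k=m_{3-j}$, and by the type $\sigma$ of arm $3-j$ at $c$. Write $\bar\sigma$ for the opposite type and $\gamma$ for the type of the other end of that arm. The mean length of the set of points giving the value $\xi$ is
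$$w(\xi)=K_{\gamma\sigma}(k)K_{\bar\sigma u}(a-k)/K_{\gamma u}(a).$$
Marking two points, we obtain
$$\mu\Big[\Big(\int g\,dc\Big)^2\Big]=\sum_{\xi,\xi'}w(\xi)w(\xi')\,\varrho(\xi,\xi')\,g(\xi)g(\xi'),$$
where $\varrho$ is symmetric and, for $k<k'$,
$$\varrho(\xi,\xi')=\frac{K_{\bar\sigma\sigma'}(k'-k)\,K_{\gamma u}(a)}{K_{\bar\sigma u}(a-k)\,K_{\gamma\sigma'}(k')}.$$
For $k=k'$ there are two such terms, one for each order of the points.

Fix a small $\theta>0$. By (3), for $k'\ge k$,
$$w(\xi')\varrho(\xi,\xi')\le C(k'-k+1)^{-1/2}+C(a-k'+1)^{-1/2},$$
and a symmetric bound holds for $k'\le k$. By the Schur test, pairs of windows at distance less than $\theta a$ contribute at most $C\sqrt\theta\,a\|g\|^2$. For the other pairs, (3) gives
$$\varrho(\xi,\xi')=(1+o(1))\sqrt{\frac{(a-k)k'}{(k'-k)a}}\qquad(k<k').$$
This is constant on each pair of windows, up to an error that tends to 0 as $\delta\to0$ and $m\to\infty$. Since $g$ has mean zero on windows, these pairs contribute $o(1)\,a\|g\|^2$.

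Now $\|Q_jg\|^2=\mu[(\int g\,dc)^2/L]/\mu(L)$. The event $\{L\ge\lambda\sqrt a\}$ contributes at most $C\lambda^{-1}\sqrt\theta\,\|g\|^2$. By Jensen's inequality, its complement contributes at most $\|g\|^2\sup_\xi\mathbb P(L<\lambda\sqrt a\mid\xi)$. This supremum is small by (5), because one of the two arms forming $A$ has size at least $a/2$. Choosing $\lambda$ and then $\theta$ proves (7).

Let $\varphi_j$ be the mean of $\varphi$ on each window. Set $g_j=\varphi-\varphi_j$ on the windows and $g_j=0$ elsewhere. Then
$$\|g_j\|^2=\mathbb E[Fg_j]=\mathbb E[(F-Q_jF)g_j]+\mathbb E[F\,Q_jg_j],$$
so that
$$\|g_j\|\le C\Delta+\kappa'\|F\|.\tag{8}$$

*Step 3: reduction to box means.* On a box of $\mathcal U$, the function $\varphi_j$ depends only on $m_j$, and $\nu$ is within an absolute constant factor of a product measure in $(m_1,m_2)$. The values with $i=3$ belong to windows of both kinds. By (4), this gives
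$$\sum_{\mathcal U}\nu\,(\varphi_1-\varphi_2)^2\le C\big(\|g_1\|^2+\|g_2\|^2\big).$$
Under a product probability measure, $\mathbb E(\varphi_1-\varphi_2)^2$ is the sum of the two variances and the squared difference of the means. So both functions are close to one constant on each box. Every value of $\xi$ has $i\neq j$ for some $j\in\{1,2\}$. Writing $\bar\varphi$ for the mean of $\varphi$ on each box, we conclude that
$$\|(\varphi-\bar\varphi)\mathbf 1_{\mathcal U}\|\le C\big(\|g_1\|+\|g_2\|\big),\tag{9}$$
with an absolute constant $C$.

*Step 4: the box means.* With probability tending to 1, the marks are distinct. The special points then span a plane binary tree $\tau$ with labelled leaves, rooted at the entrance. Each edge of $\tau$ corresponds to a piece. By (3) and the bound following it, with probability tending to 1 none of these pieces has a monotone spine.

Follow an edge of $\tau$ away from a branch point. Unless the height decreases all the way, the path enters a graft. The first such graft has its base in the same basin as the branch point.

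Suppose that $\tau_2$ is obtained from $\tau_1$ by swapping two disjoint subtrees, one of which contains the exit. When $\tau\in\{\tau_1,\tau_2\}$, swap the first grafts on the two corresponding edges, if both exist. This is an exchange, or a regrafting to the opposite side of a segment if the two grafts have the same base. It is a measure-preserving involution, and we add it to our list. It follows that
$$\big|\mathbb E[F\mathbf 1_{\tau=\tau_1}]-\mathbb E[F\mathbf 1_{\tau=\tau_2}]\big|\le C\Delta+o(1)\|F\| .$$
Any swap of two disjoint subtrees avoiding the exit is a product of three swaps with the exit. Swaps of disjoint subtrees connect all the values of $\tau$. Since $F$ is centred, we get, for fixed $q$ and every $\tau_1$,
$$|\mathbb E[F\mathbf 1_{\tau=\tau_1}]|\le C\Delta+o(1)\|F\| .$$

The fractions of $z_1,\dots,z_q$ lying in each arm are functions of $\tau$, and they approximate the numbers $m_j/m$ when $q$ is large. By (4), the indicator of each box is therefore arbitrarily close in $L^2$ to a function of $\tau$ with values in $\{0,1\}$. The number of boxes in $\mathcal U$ is bounded, and their probabilities are bounded below, in terms of $\delta$. Hence, for $q$ and then $m$ large,
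$$\|\bar\varphi\mathbf 1_{\mathcal U}\|\le C\Delta+\kappa'\|F\|.\tag{10}$$

Choose $\eta$ and $\kappa'$ small, then $\delta$, then $q$. Estimates (6), (8), (9) and (10) give the result for $m>m_0$, for some $m_0$. We may then increase $q$ so that $q\ge m_0$, ignoring the extra marks above.

*Step 5: pieces of size at most $m_0$.* For each segment, add the stretch that replaces its length $\ell$ by $\ell'=\ell-1$ if $\ell>1$, and by an independent uniform variable $\ell'\in(0,1)$ otherwise. For a function $h$ of $\ell$, set $\omega(\ell)=\mathbb E[\,|h(\ell)-h(\ell')|\mid\ell]$. Then
$$\Big|h(\ell)-\int_0^1h\Big|\le\sum_{k\ge0}\omega(\ell-k)\mathbf 1_{\ell>k},$$
and the $k$-th term has $L^p$ norm $e^{-k/p}\|\omega\|_p$. Apply this to each length in turn. With $p=2$ it settles the case $m=0$. With $p=1$ it gives $\mathbb E|F-\bar F|\le C\Delta$, where $\bar F$ is the mean of $F$ given the shape.

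For $m\ge1$, add the following move. If all leaves are marked, choose a uniform graft and move it to a uniform point of $S$. This preserves the law of $(T,\mathbf z)$. If it links two shapes with positive probability, their values of $\bar F$ differ by at most $C\Delta$.

It remains to see that these moves connect all shapes, which we prove by induction on $m$. Fix a leaf $z$. The arms can be changed at will by the induction hypothesis, so only $\xi$ matters. If $j\in\{1,2\}$ and $i\ne j$, we can regraft arm $j$ on either side of the last segment before $z$. So all values of $\xi$ with $i\ne j$ and a given $m_j$ communicate. Using this for $j=1$ and $j=2$, every value communicates with those having $i=3$ and $m_1=m_2=0$. ∎

## 4. Upper bound on the cost of a move

In this section, $T$ is a piece of size $m$ inside a height tree with $n$ leaves, and the root is on the side of its entrance. Let $\hat T$ be the union of $T$ and of everything beyond its exit. We write $x\in\hat T$ if the vertex $x$ of $G$ corresponds to a point of $\hat T$ other than the entrance.

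We assume that $\hat T$ is given as a union of at most $R$ pieces joined at their ends, one of which is $T$. The configuration is *good* if $\mathsf L(10R)$ holds and all these pieces are regular, $T$ being exempt when $m=0$. A good configuration has the following properties.

- The heights of the vertices $x\in\hat T$ lie in an interval of length $R^2n^{1/4}$.
- If $m\ge1$, each basin of $\hat T$ has length and number of nodes at most $2R^2$.
- Every path in $\hat T$ has $\Sigma(\gamma)\le4R^2\sqrt n$.

Call $\hat T$ *tame* if $\Sigma(\gamma)\le10R^2\sqrt n$ for all its paths. One regrafting or stretch applied to a good configuration gives a tame one. Indeed, a new path consists of a path in the host and a path in the graft, and at most three of its branches are new or enlarged.

Let $\mathrm{Osc}$ be the largest change in $f$ produced by one regrafting or stretch of $T$ that leads to a generic tree. Set
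$$\Psi_\eta=\frac1\eta\sum_{x\in\hat T}\mathbf 1_{\{x\text{ is }\eta\text{-tight}\}}\,\Theta_{R^6}(G,x)^2 .$$

**Proposition 7.** *Let $n$ be large. Fix the part of the tree outside $T$, and let $T$ have law $\mu$ and independent uniform marks. For almost every choice of the outside lengths,*
$$\mathbb E\big[\mathbf 1_{\rm good}\,\mathrm{Osc}^2\big]\le CR^9\sqrt{n(m+1)}\ \liminf_{\eta\to0}\mathbb E\big[\mathbf 1_{\rm tame}\Psi_\eta\big],$$
*where $C$ depends only on $q$ and $m_0$.*

*Proof.* We first treat regraftings. Fix the graft $B$, the host $A$ and the set $S$, where $A$ and $B$ now include the parts of the whole tree attached to their ends. One of $A$ and $B$ lies in $\hat T$. Assume that some admissible position of $B$ gives a good configuration. Then all positions satisfy $\mathsf L(100R)$. By (R2) and (R3),
$$\mathrm{Leb}(S)\le CR^2\sqrt{m+1}.\tag{11}$$

*The route.* Let $c<c'$ be two points of $S$, joined by an arc $[c,c']$ inside $T$. Let $c_*$ be the lowest point of this arc. If $c\ne c_*$ and the height increases at $c$, first move the base forward to the next local maximum. Then, as $y$ decreases to $H(c_*)$, place the base at the first point ahead that has height $y$. Construct a route from $c'$ in the same way, going backward, and join the two routes at $c_*$.

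The resulting route stays in $T$. It has at most four parts, on each of which the height is monotone. For almost every $(A,B)$, at most one pair of local minima has equal heights at any time. The map changes in only two ways.

(a) *Two local minima cross.* One moves with the graft and the other belongs to the host. The passage through $c_*$ is also of this form. Nothing happens unless the contour stays above the two minima on an arc joining them. In that case an edge of $\Gamma$ shrinks to zero and is flipped. Near this time both its endpoints are tight, and one of them lies in $\hat T$.

(b) *The base jumps over an excursion $X$ of the contour above the current height.* We include here the passage over a local maximum, where $X$ is arbitrarily small. In the contour of the whole tree, $X$ passes from one end of the contour of $B$ to the other. Now $X$ codes a subtree of $\Gamma$, attached by an edge $e$ at a vertex $x\in T$. So the map changes by detaching $e$ at $x$ and reattaching it elsewhere on the same face. The two attachment points are separated by the boundary arc traced by the basin of $B$ that touches the base. On one side of the jump $x$ is tight, because either $X$ is small or $x$ is just above the base.

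We check that (b) changes $f$ by at most $\Theta_{R^6}(G,x)$. If $B\subset\hat T$, slide the end of $e$ along the arc just described. Otherwise $A\subset\hat T$, and we avoid this arc. If $e$ is a bridge, slide its end around the face in the other direction. If not, the fixed end of $e$ and the two attachment points cut the boundary of a face of $G\setminus e$ into three arcs. Slide the fixed end to the new attachment point, and then slide the other end to the place just vacated. This uses only the other two arcs, which are traced by basins of $A$.

In all cases the arcs used consist of $O(R^2)$ monotone parts, each of length at most $2R^2$. The vertices on a monotone part form two ladders, so there are $O(R^3)$ of them. The slides thus pass $O(R^5)\le R^6$ vertices.

*Counting the changes.* Consider a monotone part of the route. The minima of $A$ involved in (a) or (b) lie on two ladders starting from the highest point of this part. The minima of $B$ involved in (a) lie on two ladders starting from its base. One of these two families lies in $\hat T$, so it has $O(R^3n^{1/4})$ members. The base travels a height of at most $Rn^{1/4}$, so each member meets $O(R^3n^{1/4})$ members of the other family. The route therefore has $O(R^6\sqrt n)$ changes.

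Let $\mathcal R$ be the union of the routes between points of $S$. Changes occur at finitely many positions. Each is adjacent, for small $\eta$, to an interval of length $\eta$ in $\mathcal R$ on which the map is constant and the relevant vertex is $\eta$-tight. By the Cauchy–Schwarz inequality, the squared oscillation of $f$ over $S$ is at most
$$CR^6\sqrt n\ \liminf_{\eta\to0}\int_{\mathcal R}\Psi_\eta(A\oplus_{c}B)\,dc .\tag{12}$$

We now integrate over $(A,B)$ and over the original position of $B$. The latter integral gives the factor (11). The measure $dc$ in (12) turns the remaining integral back into an expectation under $\mu$, with a sum over grafts. By Fatou's lemma, regraftings contribute at most
$$CR^8\sqrt{n(m+1)}\ \liminf_{\eta\to0}\mathbb E[M\,\Psi_\eta].$$
Here $M$ is the number of grafts of the marked piece that have a good admissible position and whose base lies in their own set $\mathcal R$. If $M\ge1$, then $\hat T$ is tame.

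*Bounding $M$.* The base of a counted graft lies on the subtree spanned by all special points. This subtree has $O(q)$ branch points and edges. So it is enough to count the grafts based inside one such edge and pointing away from one of its endpoints $b$. They are nested, and their hosts all have the same spanned subtree, which contains $b$.

Let $B_*$ be the smallest of these grafts, and consider a good configuration obtained by moving $B_*$. By (R2), at most $R$ of the other bases lie before the first peak $p$ on the path from $b$.

The subtree beyond $p$ contains no point of $S$. A route that reaches a base in this subtree must therefore pass through $p$, or jump over it, and the base is the lowest point of the contour arc leading to it from $p$. Hence the grafts beyond $p$ split into two sequences, one for each direction, in which each graft is exposed in the previous one. Apart from $B_*$ itself, these sequences persist when $B_*$ is moved to $S$, and they then contain no end. By (R4), each has at most $R$ terms. Thus $M\le CR$, which gives the required bound for regraftings.

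*Stretches.* A stretch translates everything beyond one segment by at most 1, so only changes of kind (a) occur. The moving minima lie in $\hat T$, and the same count gives $O(R^6\sqrt n)$ changes. The argument leading to (12) applies, with the length of the segment in place of $c$. The factor (11) is replaced by a constant, because the exponential density changes by a factor at most $e$ over a unit interval. The number of segments is bounded in terms of $m_0$. ∎

## 5. Relaxation time and isoperimetric inequality

*Proof of Theorem 1.* By irreducibility we may assume that $n$ is large. Let $f$ be centred, and view it as a function of $\mathcal T$ by Lemma 4. Set $D=\lceil7\log_2n\rceil$. Choose $\kappa$, depending only on $\varepsilon$, such that $(1-\kappa)^{-D}\le n^\varepsilon$. Take $q$ and $m_0$ from Proposition 6.

*The recursive decomposition.* Choose a uniform non-root leaf of $\mathcal T$ as an exit. This makes $\mathcal T$ a piece $T_\varnothing$ with law $\mu$. Split it as in Section 2.3, and then split recursively every arm of positive size. We obtain at most $3n$ pieces $T_v$, indexed by words $v$ in $\{1,2,3\}$, with sizes $m_v$ and data $\xi_v$. All sums below are over the words for which $T_v$ exists.

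Let $\mathcal F_\varnothing$ be trivial, and set
$$\mathcal F_{v1}=\sigma(\mathcal F_v,\xi_v),\qquad\mathcal F_{v2}=\sigma(\mathcal F_{v1},T_{v1}),\qquad\mathcal F_{v3}=\sigma(\mathcal F_{v2},T_{v2}).$$
Given $\mathcal F_v$, the unrevealed part of $\mathcal T$ consists of at most $2|v|+1$ independent pieces with laws $\mu$. The important point is that $\hat T_v$ is a union of some of these pieces, as one checks by induction.

Let $F_v=\mathbb E[f\mid\mathcal F_v,T_v]$ and $W_v=\operatorname{Var}(F_v\mid\mathcal F_v)$. Orthogonality of martingale increments gives
$$W_v=\operatorname{Var}\big(\mathbb E[F_v\mid\mathcal F_v,\xi_v]\ \big|\ \mathcal F_v\big)+\mathbb E[W_{v1}+W_{v2}+W_{v3}\mid\mathcal F_v],$$
the last term being absent if $m_v=0$. Apply Proposition 6 to each piece, write $\Delta_v$ for the corresponding quantity, and iterate. We obtain
$$\operatorname{Var}(f)\le n^\varepsilon\Big(C\,\mathbb E\sum_{|v|<D}\Delta_v^2+\mathbb E\sum_{|v|=D}W_v\Big).\tag{13}$$

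*The deep pieces.* We use a backward analysis [18]. Fix $\mathcal T$. The decomposition can be generated by taking the non-root leaves in uniform order and splitting each piece at its first leaf. Fix a segment. Given the set of the first $k$ leaves, at most four of them would change the piece containing this segment if they were removed. The number $Z$ of times that this piece is split therefore satisfies
$$\mathbb E[2^Z\mid\mathcal T]\le\prod_{k=2}^n(1+4/k)\le n^4 .$$
So, given $\mathcal T$, the mean number of pieces of generation $D$ is at most $3n^52^{-D}\le3n^{-2}$. Since $W_v\le\mathbb E[f^2\mid\mathcal F_v]$, the last term in (13) is at most $3n^{-2}\operatorname{Var}(f)$.

*The atypical configurations.* Let $|v|<D$. Let $\mathcal T'$ be obtained from $\mathcal T$ by applying the move of Proposition 6 to $T_v$, and write $f'=f(\mathcal T')$. Given $\mathcal F_v$, the law of $\mathcal T'$ with its marks is at most $C$ times that of $\mathcal T$. Moreover
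$$\Delta_v^2\le\mathbb E\Big[\mathbb E\big[\,|f-f'|\ \big|\ \mathcal F_v,\xi_v\big]^2\ \Big|\ \mathcal F_v\Big].$$
We split the inner expectation into three cases.

First, both trees may violate $\mathsf L(R)$. Then we bound $|f-f'|$ by $|f|+|f'|$. Since $f$ depends only on $G$, (1) gives $\mathbb E[f^2\mathbf 1_{\mathsf L(R)\text{ fails}}]\le n^{-5}\operatorname{Var}(f)$.

Second, one of the regularity conditions in the definition of a good configuration may fail for $\mathcal T$ or $\mathcal T'$. This has conditional probability at most $n^{-5}$ given $(\mathcal F_v,\xi_v)$. Indeed, Lemma 5 applies to the pieces of $\hat T_v$. If $m_v\ge1$, each value of $\xi_v$ has probability at least $cn^{-2}$ by (4). If $m_v=0$, the piece $T_v$ is exempt. By the Cauchy–Schwarz inequality, this case contributes at most $Cn^{-5}\,\mathbb E[f^2\mid\mathcal F_v]$.

In the remaining case both trees are good. Then $|f-f'|\le\mathrm{Osc}_v(\mathcal T)+\mathrm{Osc}_v(\mathcal T')$ almost surely. For an exchange, this follows from the splitting into two regraftings in Section 2.5.

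Summing over the at most $3n$ pieces,
$$\mathbb E\sum_{|v|<D}\Delta_v^2\le C\,\mathbb E\sum_{|v|<D}\mathbf 1_{\rm good}\,\mathrm{Osc}_v^2+Cn^{-4}\operatorname{Var}(f).\tag{14}$$

*The congestion.* Fix a generation $d<D$ and a vertex $x$. The pieces of generation $d$ with $x\in\hat T_v$ lie along the path from the root to $x$, and no two share a segment. Consider the first one for which $\hat T_v$ is tame, and let $\gamma$ be the path from its entrance to $x$. From this piece on, each piece but the last has its spine on $\gamma$. Subadditivity of the square root gives
$$\sum_{|v|=d,\ x\in\hat T_v,\ \hat T_v\text{ tame}}\sqrt{m_v+1}\le\Sigma(\gamma)+\sqrt n\le11R^2\sqrt n .$$
We now use Proposition 7, Fatou's lemma, (2) and Lemma 3:
$$\begin{aligned}\mathbb E\sum_{|v|=d}\mathbf 1_{\rm good}\,\mathrm{Osc}_v^2&\le CR^{11}n\,\liminf_{\eta\to0}\frac1\eta\,\mathbb E\sum_x\mathbf 1_{\{x\text{ is }\eta\text{-tight}\}}\Theta_{R^6}(G,x)^2\\&\le CR^{35}n\,\mathcal E(f).\end{aligned}$$
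Inserting this into (14) and (13), we get
$$\operatorname{Var}(f)\le CD\,n^{1+36\varepsilon}\,\mathcal E(f)+Cn^{\varepsilon-2}\operatorname{Var}(f).$$
The last term can be absorbed for large $n$. Since $\varepsilon$ is arbitrary, this proves (i).

The Dirichlet form of the flip walk is $\mathcal E/(4(3n-6))$, which gives the bound on the relaxation time. The mixing time is at most a constant times the relaxation time multiplied by $\log|\mathbb T_n|$ [13, Chapter 12], and $\log|\mathbb T_n|=O(n)$. This proves (ii). ∎

*Proof of Corollary 2.* Apply Theorem 1(i) to $f=\mathbf 1_A$. Its variance is at least $|A|/(2|\mathbb T_n|)$. By reversibility, $\mathcal E(f)$ is $2/|\mathbb T_n|$ times the sum in the statement. ∎

## Appendix. Proof of Lemma 5

Complete a piece into a height tree as follows. An end of type $u$ becomes a leaf. An end of type $d$ becomes a node, with two new branches each made of a peak and a leaf. By (3), this changes probabilities by at most a polynomial factor. It is therefore enough to treat a uniform height tree with at most $n+4$ leaves. We say that an event is *negligible* if its probability is $O(n^{-p})$ for every $p$. Each bound below holds with $R$ replaced by any fixed positive power of $n$. Since the tree is invariant under rerooting at a uniform leaf, union bounds over leaves are harmless.

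*(R2).* Trees whose root basin has $k$ peaks have generating function $\mathrm{Cat}_{k-1}V^k$, which is at most $(2/3)^k$ at $\rho$. The root basin thus has $k$ peaks with probability at most $Cn^{3/2}(2/3)^k$. Such a basin has $k-1$ nodes and $2k-1$ independent exponential lengths. Hence the failure of (R2) is negligible.

*(R3).* It suffices to consider the spine $\gamma$ of a piece of types $(u,u)$ and large size $m$. Set $x=\rho\exp(-C_0(\log m)^2/m)$, and write $V=\sum V_kx^k$. Since $V_k=O(\rho^{-k}k^{-3/2})$,
$$\sum_{k\le m}V_kx^ke^{\sqrt{k/m}}\le V(x)+\frac{C\log m}{\sqrt m}\le V(\rho e^{-1/m})$$
if $C_0$ is large, by the square-root singularity. The same holds for $U$. The series $\sum J(NJ)^k$ is increasing in $U$ and $V$, so
$$K_{uu}(m)\,x^m\,\mathbb E\big[e^{\Sigma(\gamma)/\sqrt m}\big]\le U'(\rho e^{-1/m})\le C\sqrt m .$$
Thus $\mathbb E[e^{\Sigma(\gamma)/\sqrt m}]\le Cm\,e^{C_0(\log m)^2}$, and Markov's inequality concludes.

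*(R1).* Condition on the plane tree formed by the basins, distinguishing a uniform peak of the root basin. The basins are then independent. A basin is described by the heights $H_1,\dots,H_k$ of its peaks in cyclic order, and by the heights $h_l<\min(H_l,H_{l+1})$ of the minima between them. Modulo translation, these have density proportional to $\exp(-\sum(H_l-h_l))$. Integrating out the $h_l$ gives a density proportional to $\exp(-\frac12\sum|H_l-H_{l+1}|)$, which is invariant under $H\mapsto-H$.

Along a path, the height differences between successive peaks are therefore independent and symmetric. Outside a negligible event, (R2) and (R3) show that they are bounded by $R^{1/3}$ and that there are at most $R^{1/3}\sqrt n$ of them. Conditioning on their absolute values and applying Hoeffding's inequality gives (R1).

*(R4).* Consider a Boltzmann graft, whose shape has probability $\rho^{k}/U(\rho)$ when it has $k$ leaves. It has $k$ leaves with probability of order $k^{-3/2}$. Viewing its base as a leaf, it is a height tree. For a fixed direction, the bases of the grafts exposed in it form a ladder. Apply (1) and (R1) at size $k$. They show that, given $k$, the number of exposed grafts has mean $O(k^{1/3})$. Its unconditional mean is therefore finite.

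Whether $B'$ is exposed in $B$ does not depend on the interior of $B'$. If it is, then a graft inside $B'$ is exposed in $B$ exactly when it is exposed in $B'$. Let $\vartheta$ be the mean number of maximal exposed grafts. Boltzmann weights factorize, so the mean number of exposed grafts at nesting depth $l$ is $\vartheta^l$. We have just seen that $\sum_l\vartheta^l<\infty$, and hence $\vartheta<1$.

A Boltzmann graft thus begins a sequence as in (R4) with probability at most $2\vartheta^{R-1}$. In a uniform tree, each graft is a Boltzmann graft conditioned on its size. Conditioning and summing over grafts cost only polynomial factors, so the failure of (R4) is negligible. ∎
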